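\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\tensor}{\mathbin{\overline{\otimes}}}

\begin{document}

\title{$W^*$-superrigidity of Artin groups over finite and infinite graphs}
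\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study group von Neumann algebras of Artin groups whose defining graph is countable, has at least three vertices, and has all labels at least $6$. We prove that such a group is $W^*$-superrigid if and only if the graph is connected and has no separating vertex or edge. In particular, almost every Artin group of a given rank $n\ge3$ is determined, among all groups, by its von Neumann algebra and by its reduced $C^*$-algebra. The proof turns a second group basis of the algebra into a quantum automorphism of the intersection graph.
\end{abstract}

\section{Introduction}
{\renewcommand{\thefootnote}{}\footnotetext{\textbf{MSC 2020}: 46L10, 20F36, 20F65. \textbf{Key words}: Artin groups, $W^*$-superrigidity, Deligne complex, quantum automorphisms.}}

In \cite{Oya24}, Oyakawa derived relative bi-exactness and primeness for graph products over infinite graphs from the boundary dynamics of the extension graph. Results of this kind restrict how the group von Neumann algebra $L(G)$ can be decomposed. The strongest restriction one can ask for is that it come from only one group. A countable group $G$ is called \emph{$W^*$-superrigid} if every trace-preserving $*$-isomorphism $\theta\colon L(G)\to L(H)$, where $H$ is an arbitrary group, has the form
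\[
\theta(u_g)=\chi(g)\,w\,v_{\delta(g)}\,w^*\qquad(g\in G)
\]
for an isomorphism $\delta\colon G\to H$, a character $\chi\colon G\to\TT$ and a unitary $w\in L(H)$. Here $u_g$ and $v_h$ are the canonical unitaries.

A non-trivial finitely generated right-angled Artin group is never $W^*$-superrigid, because replacing a vertex group $\ZZ$ by $\ZZ^2$ does not change the von Neumann algebra. We show that this flexibility disappears when the commutation relations are replaced by longer braid relations. Given a simplicial graph $\Gamma$ whose edges $e$ carry labels $m_e\ge2$, the \emph{Artin group} $A_\Gamma$ is generated by $V(\Gamma)$, with the relation $sts\cdots=tst\cdots$ ($m_e$ letters on each side) for each edge $e=\{s,t\}$. We call $\Gamma$ \emph{twistless} if it is connected and stays connected after deleting any one vertex or any two adjacent vertices.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a countable graph with at least three vertices and with all labels at least $6$. Then $A_\Gamma$ is $W^*$-superrigid if and only if $\Gamma$ is twistless.
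\end{thm}

The first $W^*$-superrigid groups were the generalized wreath products of Ioana, Popa and Vaes \cite{IPV13}. Later examples include left-right wreath products \cite{BV14}, certain amalgams \cite{CI18} and wreath-like products with property (T) \cite{CIOS23}. The recent preprint \cite{OAI26a} treats lattices with property (T). In the opposite direction, by \cite{OAI26b} the free group factors, which correspond to graphs without edges, are all isomorphic. Rigidity for graph products is studied in \cite{CDD23,BCC24,HI25}, and free product decompositions of Artin group factors in \cite{DHKT26}. I know of no non-trivial Artin group shown to be $W^*$-superrigid in the literature.

Theorem \ref{thm:main} applies to all complete graphs with at least three vertices and labels at least $6$, so it describes the typical Artin group.

\begin{cor}\label{cor:main}
\begin{itemize}
\item[(1)] Let $\Gamma$ be a twistless graph as in Theorem \ref{thm:main}. If $H$ is any group with $C^*_r(H)\cong C^*_r(A_\Gamma)$, then $H\cong A_\Gamma$.
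\item[(2)] Fix $n\ge3$ and label the pairs of $n$ vertices independently and uniformly in $\{2,\dots,N,\infty\}$, where $\infty$ means no edge. The probability that the resulting Artin group is $W^*$-superrigid tends to $1$ as $N\to\infty$.
\end{itemize}
\end{cor}

\begin{proof}
(1) The group $A_\Gamma$ is a directed union of torsion-free acylindrically hyperbolic groups \cite{MP22}. Hence $C_r^*(A_\Gamma)$ has a unique trace \cite{DGO17}, and the isomorphism extends to the von Neumann algebras. (2) With probability tending to $1$, all labels are finite and at least $6$.
\end{proof}

The role of the extension graph is played here by the \emph{intersection graph} $I$ of $A_\Gamma$ (Definition \ref{def:I}). Its automorphisms were studied in \cite{Cri05,HOV24}. Following Kida's strategy for mapping class groups \cite{Kid10}, Horbez and Huang \cite{HH20} used it to prove measure equivalence superrigidity for many two-dimensional Artin groups, under assumptions that include a restriction on the symmetries of $\Gamma$. Our plan is modelled on theirs. A measure equivalence coupling gives a random automorphism of $I$. A group factor has no underlying measure space, and what we obtain instead is a non-commutative object (see Definition \ref{def:quantum}).

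\begin{thm}\label{thm:intro quantum}
Let $\Gamma$ be a twistless graph as in Theorem \ref{thm:main}, and suppose $L(A_\Gamma)=L(H)$. Then the comultiplication of $L(H)$ induces an $A_\Gamma\times A_\Gamma$-equivariant local quantum automorphism of $I$.
\end{thm}

The proof of Theorem \ref{thm:intro quantum} combines boundary amenability, used as in \cite{Oza04,Oza06,Oya24}, with Popa's intertwining technique \cite{Pop06}. The symmetry between the two actions in it is suggested by von Neumann equivalence \cite{IPR24}. We then show that this quantum automorphism is classical enough for the height criterion of \cite{IPV13} to apply. This uses an elementary argument of the kind found in Schmidt's work on the Petersen graph \cite{Sch18}, two lemmas on polygons in the Deligne complex that are close to those of \cite{Cri05,BMV24}, and a dimension count. The dimension count is what removes any assumption on the symmetries of $\Gamma$.

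Section \ref{sec:prelim} collects background and Section \ref{sec:cycles} proves the two lemmas on polygons. Sections \ref{sec:amenable} and \ref{sec:quantum} prove Theorem \ref{thm:intro quantum}. Section \ref{sec:dihedral} treats one edge of $\Gamma$ at a time, and Section \ref{sec:superrigid} completes the proof of Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\Gamma$ is a countable graph with at least three vertices and all labels at least $6$, and $G=A_\Gamma$. Cycles in graphs are embedded.

\subsection{Artin groups and the Deligne complex}

References for this subsection are \cite{CD95,Cri05,MP22}. By \cite{vdL83}, a set of vertices of $\Gamma$ generates the Artin group of the induced subgraph. Let $\R\subset G$ be the set of conjugates of elements of $V(\Gamma)$.

For an edge $e=\{s,t\}$ with label $m$, the group $G_e=\la s,t\ra$ has infinite cyclic center. The quotient by the center is the Hecke group $\ZZ/2*\ZZ/m$ if $m$ is odd, and its index two subgroup $\ZZ*\ZZ/\frac m2$ if $m$ is even. It acts faithfully and edge-transitively on the tiling of the hyperbolic plane by regular ideal $m$-gons. The elements $s$ and $t$ generate the stabilizers of the two ends of an edge, and each moves the polygons at its fixed vertex by one step. Thus the vertices of the tiling are identified with the conjugates of $s$ and $t$ in $G_e$, and the edges with the pairs $\{gsg^{-1},gtg^{-1}\}$, $g\in G_e$.

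The \emph{Deligne complex} $D$ is the geometric realization of the poset of cosets $\{g\}$, $g\la s\ra$ and $gG_e$. These are its vertices of \emph{rank} $0$, $1$ and $2$. Vertices of rank $0$ are called \emph{chambers} and are identified with elements of $G$. The vertex $gG_e$ has \emph{type} $e$, and $v_e$ denotes the vertex $G_e$. Let $D_0$ be the graph spanned by the vertices of ranks $1$ and $2$.

For a vertex $v$ of rank $2$ and type $e$, let $G_v$ be its stabilizer, $z_v$ a generator of the center of $G_v$, and $\Theta_v$ the $1$-skeleton of the corresponding tiling. The graph $\Theta_v$ has girth $m_e$. The link of $v$ is the barycentric subdivision of a graph $\Lambda_v$, whose vertices are the rank $1$ neighbors of $v$ and whose edges are the chambers at $v$. By the previous paragraph, the natural map
\[
\Lambda_v\to\Theta_v,\qquad g\la s\ra\mapsto gsg^{-1},
\]
is a covering. The girth of $\Lambda_v$ is at least $2m_e\ge12$ by \cite[Lemma 6]{AS83}.

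Make each triangle of $D$ hyperbolic, with angles $\pi/3$, $\pi/2$, $\pi/12$ at its vertices of rank $0$, $1$, $2$. The complex $D$ is simply connected and satisfies the link condition, so it is a complete $\mathrm{CAT}(-1)$ space \cite{BH99}. Points outside $D_0$ have trivial stabilizer, and an edge of $D_0$ at $g\la s\ra$ has stabilizer $\la gsg^{-1}\ra$. Convexity of fixed sets and the description of $\Theta_v$ give the following standard facts.
\begin{itemize}
\item For $r\in\R$ and $n\neq0$, the fixed set of $r^n$ is a convex tree $T_r\subset D_0$ independent of $n$. Each edge of $D_0$ lies in exactly one such tree. Two distinct trees share at most one vertex, which has rank $2$. We have $v\in T_r$ if and only if $r$ is a vertex of $\Theta_v$.
\item For $n\ne0$, the fixed set of $z_v^n$ is $\{v\}$.
\item The common stabilizer of two distinct vertices of $D$ is contained in some $\la r\ra$, $r\in\R$.
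\end{itemize}

\begin{defn}\label{def:I}
The \emph{intersection graph} $I$ is the bipartite graph whose vertices are the elements of $\R$ and the rank $2$ vertices of $D$, with $r$ adjacent to $v$ when $v\in T_r$. Put $Z_r=\la r\ra$ and $Z_v=\la z_v\ra$. The stabilizer $G_\gamma$ of a vertex $\gamma$ of $I$ is the centralizer of $Z_\gamma$.
\end{defn}

\begin{defn}
For $b\in\R$, let $F_b$ be the following bipartite graph. On one side are the chambers $h$ such that $b=hsh^{-1}$ for some $s\in V(\Gamma)$. Such an $h$ is joined to the elements of
\[
N_b(h)=\{hth^{-1}\mid t\text{ is adjacent to }s\text{ in }\Gamma\}\subset\R,
\]
and these elements form the other side.
\end{defn}

\begin{lem}\label{lem:basic}
\begin{itemize}
\item[(1)] If $\gamma\neq\delta$ are vertices of $I$, then $Z_\gamma\cap Z_\delta=\{1\}$. Moreover $Z_\delta\subset G_\gamma$ if they are adjacent, and $Z_\delta\cap G_\gamma=\{1\}$ otherwise.
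\item[(2)] The graph $F_b$ is a forest.
\item[(3)] If $\Gamma$ is twistless, then every edge of $\Gamma$ lies on a cycle, every $G_\gamma$ is non-amenable, and $G$ is i.c.c.
\end{itemize}
\end{lem}

\begin{proof}
(1) Non-trivial elements of $Z_\gamma$ and $Z_\delta$ have different fixed sets. If two such elements commute, they have a common fixed point, which is a rank $2$ vertex $v$. They cannot act on $\Theta_v$ as parabolics with different fixed points, so $v\in\{\gamma,\delta\}$ and $\gamma,\delta$ are adjacent. The converse is clear.

(2) Send a chamber to its rank $1$ neighbor on $T_b$, and send $a\in\R$ to $T_a\cap T_b$. Since $\Lambda_v\to\Theta_v$ is a covering, this is a locally injective map $F_b\to T_b$.

(3) There is no separating vertex, so every edge lies on a cycle and every $T_r$ contains two vertices $v,w$ of rank $2$. By ping-pong on $T_r$, the elements $z_v,z_w\in G_r$ generate a free group of rank two. The groups $G_v$ are clearly non-amenable. An element with finite conjugacy class commutes with a power of each $z_v$. It therefore fixes every rank $2$ vertex, hence an edge of every $T_r$, and so it is trivial.
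\end{proof}

\subsection{Group von Neumann algebras and amenable actions}

The \emph{height} of $x\in L(H)$ is $\hgt_H(x)=\max_{k\in H}|\tau(xv_k^*)|$.

\begin{thm}[{\cite[Theorem 3.1]{IPV13}}]\label{thm:IPV}
Let $K$ and $H$ be i.c.c.\ groups with $L(K)=L(H)$. If $\inf_{g\in K}\hgt_H(u_g)>0$, then there are a unitary $w$, a character $\chi$ of $K$ and an isomorphism $\delta\colon K\to H$ with $wu_gw^*=\chi(g)v_{\delta(g)}$ for all $g\in K$.
\end{thm}

A group is exact if and only if its von Neumann algebra is weakly exact \cite{Oza07}. Hence exactness depends only on the von Neumann algebra. We use it through the following standard lemma.

\begin{lem}\label{lem:reflexive}
Let $\pi_1,\dots,\pi_n$ be commuting unital representations of $C^*$-algebras $B_1,\dots,B_n$ on $\HH$, and let $\varphi$ be a state on $\mathbb B(\HH)$. Suppose that $B_1$ is the left or right von Neumann algebra of an exact group, with reduced $C^*$-algebra $B_0\subset B_1$, and that $\varphi\circ\pi_1$ is normal. If the functional
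\[
x_1\otimes\dots\otimes x_n\mapsto\varphi(\pi_1(x_1)\cdots\pi_n(x_n))
\]
is contractive for the minimal norm on $B_0\odot B_2\odot\dots\odot B_n$, then it is so on $B_1\odot\dots\odot B_n$.
\end{lem}

\begin{proof}
By Cauchy--Schwarz the functional is normal in $x_1$. Exact $C^*$-algebras are locally reflexive \cite[Chapter 9]{BO08}. So the identity of a finite-dimensional operator system in $B_1$ is a point-ultraweak limit of completely contractive maps into $B_0$. Apply these maps to the first factor.
\end{proof}

We call a Borel $G$-space $Y$ \emph{amenable} if, for every Borel probability measure $\nu$ on $Y$, every finite $F\subset G$ and every $\e>0$, there is a Borel map $m\colon Y\to\Prob(G)$ with $\int\|m(gy)-gm(y)\|_1\,d\nu(y)<\e$ for $g\in F$. A countable $G$-set $S$ with amenable stabilizers is amenable. By composition, so is any $Y$ that admits Borel maps $m_n\colon Y\to\Prob(S)$ with $\|m_n(gy)-gm_n(y)\|_1\to0$ for all $g$ and $y$. We call such maps \emph{asymptotically equivariant}.

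\subsection{Quantum isomorphisms of graphs}

A \emph{measurement} $X$ is a countable family of orthogonal projections $X(a)$ with sum $1$. We write $X(S)=\sum_{a\in S}X(a)$. A vector $\xi$ \emph{charges} the value $a$ if $X(a)\xi\ne0$.

\begin{lem}\label{lem:chain}
Let $X_1,\dots,X_n$ be measurements, and suppose that $\xi$ charges the value $a_n$ of $X_n$. Then there are values $a_i$ of $X_i$ for $i<n$, all charged by $\xi$, with $X_{i+1}(a_{i+1})X_i(a_i)\neq0$.
\end{lem}

\begin{proof}
Use $X_{i+1}(a_{i+1})\xi=\sum_aX_{i+1}(a_{i+1})X_i(a)\xi$ and descending induction.
\end{proof}

\begin{lem}\label{lem:commute}
Let $X,Y$ be measurements and $\bowtie$ a relation such that $X(a)Y(d)=0$ unless $a\bowtie d$. Fix a value $a$ of $X$ and a set $S$ of values of $Y$. Suppose that for each $a'\neq a$ the set $\{d\mid a\bowtie d,\ a'\bowtie d\}$ is contained in $S$ or disjoint from $S$. Then $X(a)$ commutes with $Y(S)$.
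\end{lem}

\begin{proof}
For $a'\ne a$, the operator $X(a)Y(S)X(a')$ equals $X(a)X(a')=0$ in the first case and is $0$ in the second. Hence $X(a)Y(S)=X(a)Y(S)X(a)$ is self-adjoint.
\end{proof}

\begin{defn}\label{def:quantum}
A \emph{quantum isomorphism} $\G\to\G'$ of countable graphs is a matrix of projections $X_\gamma(c)$ on a non-zero Hilbert space, indexed by $V(\G)\times V(\G')$, with two properties. Its rows and columns are measurements, and $X_\gamma(c)X_\delta(d)=0$ whenever exactly one of $\{\gamma,\delta\}$ and $\{c,d\}$ is an edge. We call it \emph{local} if $X_\gamma$ and $X_\delta$ commute for adjacent $\gamma,\delta$. This is the condition of Bichon \cite{Bic03}.
\end{defn}

By Lemma \ref{lem:commute}, locality is automatic if $\G'$ has no cycle of length $4$.

For a vertex $\gamma$ of $\G$, let $d_\gamma$ be the path distance in $\G\setminus\{\gamma\}$, possibly infinite. If $\gamma$ lies on a cycle, let $\ell(\gamma)$ be the least value of $d_\gamma$ on pairs of distinct neighbors of $\gamma$. Let $\G[\gamma]$ be the graph on the neighbors of $\gamma$ whose edges are the pairs attaining this value.

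\begin{lem}\label{lem:distance}
Let $X\colon\G\to\G'$ be a quantum isomorphism.
\begin{itemize}
\item[(1)] Let $\delta,\delta'\neq\gamma$. If $X_\gamma(c)\xi=X_\delta(d)\xi=\xi$ and $X_{\delta'}(d')\xi\neq0$, then $d_\gamma(\delta,\delta')=d_c(d,d')$.
\item[(2)] Suppose that $X$ is local, $\gamma$ lies on a cycle and $X_\gamma(c)\neq0$. Then $\ell(\gamma)=\ell(c)$, and $X$ restricts on the range of $X_\gamma(c)$ to a quantum isomorphism $\G[\gamma]\to\G'[c]$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Apply Lemma \ref{lem:chain} to the rows along a path from $\delta$ to $\delta'$ avoiding $\gamma$. This gives a path of the same length from $d$ to $d'$. It avoids $c$, because $X_{\delta''}(c)\xi=0$ for $\delta''\ne\gamma$. The reverse inequality follows by using columns.

(2) On this range, the entries indexed by neighbors of $\gamma$ and of $c$ form a matrix whose rows and columns are measurements. By (1), $X_{\delta'}(d')X_\delta(d)\neq0$ there only if $d_\gamma(\delta,\delta')=d_c(d,d')$. Every pair $(\delta,\delta')$ and every pair $(d,d')$ occurs in such a non-zero product, and the claim follows.
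\end{proof}

\begin{lem}\label{lem:tiling}
For every quantum isomorphism $X\colon\Theta_v\to\Theta_c$, there is a measurement $\Phi$ on the set of isomorphisms $\psi\colon\Theta_v\to\Theta_c$ such that $X_r(a)=\Phi(\{\psi\mid\psi(r)=a\})$.
\end{lem}

\begin{proof}
The quantum isomorphism is local. In a tiling $\Theta$ by $m$-gons, $\Theta[s]$ is a bi-infinite line and $\ell(s)=m-2$. By Lemma \ref{lem:distance}(2), both tilings have the same $m$, and the induced quantum isomorphisms of lines are again local. Hence, for three consecutive vertices $t,s,t'$ of a polygon, $X_t,X_s,X_{t'}$ commute, and their joint values are consecutive vertices of a polygon. Let $\xi$ be a joint eigenvector, and let $\psi$ be the unique isomorphism taking these values. It suffices to show $X_r(\psi(r))\xi=\xi$ for all $r$.

Suppose this holds at three consecutive vertices $t,s,t'$ of some polygon. For any other vertex $r$ of that polygon, $\psi(r)$ is determined by its $d_{\psi(s)}$-distances to $\psi(t)$ and $\psi(t')$. So it holds at $r$ by Lemma \ref{lem:distance}(1). Let $t''\ne t'$ be the other neighbor of $t$ in $\Theta_v[s]$. Then $\psi(t'')$ is the only neighbor of $\psi(s)$ other than $\psi(t')$ at $d_{\psi(s)}$-distance $m-2$ from $\psi(t)$. So it holds at $t''$ too. Thus the property passes from each polygon to all adjacent polygons.
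\end{proof}

\section{Cycles in the intersection graph}\label{sec:cycles}

From here through Theorem \ref{thm:superrigid}, $\Gamma$ is twistless. For a cycle $C=(s_1,\dots,s_k)$ of $\Gamma$ with edges $e_i=\{s_i,s_{i+1}\}$ and for $h\in G$, let $hC$ be the cycle
\[
(hs_1h^{-1},\,hv_{e_1},\,\dots,\,hs_kh^{-1},\,hv_{e_k})
\]
of $I$. We say that it \emph{lies in the chamber} $h$. This section gives two criteria for a closed walk in $I$ to lie in a chamber.

A closed walk $(r_1,v_1,\dots,r_k,v_k)$ in $I$ without backtracking defines a \emph{polygon} in $D_0$, with sides $[v_{i-1},v_i]\subset T_{r_i}$ and corners $v_i$. To fill polygons, attach to $D_0$ one $2$-cell for each chamber and each cycle of $\Gamma$. The result is simply connected, because $D$ is and $\Gamma$ is connected. So each cycle of $D_0$ bounds a van Kampen diagram homeomorphic to a disc.

We always choose a diagram minimizing the total perimeter of its faces. Two faces sharing an edge then belong to different chambers. Otherwise we could erase that edge and refill inside the chamber with smaller total perimeter. Hence the faces around a vertex mapped to a rank $2$ vertex $v$ describe a path without backtracking in $\Lambda_v$, and so in $\Theta_v$. Call the number of faces at a vertex its \emph{degree}. We obtain the following.
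\begin{itemize}
\item[(a)] Interior vertices have degree at least $2$ in rank $1$, and at least $12$ in rank $2$.
\item[(b)] A boundary vertex of rank $2$ whose two boundary edges lie in one tree $T_r$ has degree at least $6$.
\item[(c)] If its boundary edges lie in $T_r$ and $T_{r'}$, with $r,r'$ adjacent in $\Theta_v$, its degree is $1$ or at least $5$.
\end{itemize}

Given angles at the corners of the faces, the curvature of a face is $2\pi$ minus the sum of its exterior angles. The curvature of an interior (resp.\ boundary) vertex is $2\pi$ (resp.\ $\pi$) minus the sum of the angles there. By the combinatorial Gauss--Bonnet formula \cite{MW02}, the total curvature is $2\pi$.

\begin{lem}\label{lem:shortest}
Every shortest cycle of $I$ through a given vertex $\gamma$ lies in a chamber. Consequently $I[v]=\Theta_v$ for $v$ of rank $2$, and for $r\in\R$ every edge of $I[r]$ joins vertices at distance $2$ in $T_r$.
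\end{lem}

\begin{proof}
Let the cycle have length $2k$. Its polygon is embedded, since an intersection of non-consecutive sides would give a shorter cycle through $\gamma$. In a diagram for it, put the angle $\pi$ at all corners of rank $1$ and $\pi/6$ at all corners of rank $2$. By (a) and (b), only the $k$ corners of the polygon can be vertices of positive curvature, and each has curvature at most $5\pi/6$. If the face $f$ has $n_f\ge3$ vertices of rank $2$, we get
\[
\sum_f\Big(\frac{5\pi}6n_f-2\pi\Big)\le\frac{5\pi}6k-2\pi .
\]
All terms on the left are positive. A face at the corner $\gamma$, or along the side in $T_\gamma$, defines a cycle of $I$ through $\gamma$. It has $n_f\ge k$, so it is the only face. The last assertions follow, using that $G_v$ is transitive on the edges of $\Theta_v$.
\end{proof}

\begin{lem}\label{lem:induced}
Let $C$ be an induced cycle of $\Gamma$ with consecutive edges $e_1,\dots,e_k$. Let $(r_1,v_1,\dots,r_k,v_k)$ be a closed walk in $I$ such that, for all $i$, the vertex $v_i$ has type $e_i$ and $r_i,r_{i+1}$ are adjacent in $\Theta_{v_i}$. Then the walk equals $hC$ for some $h\in G$.
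\end{lem}

\begin{proof}
The polygon of the walk has no backtracking. Take a minimal non-trivial closed subpath, with base vertex $w$, and fill it with a diagram. Call a rank $2$ vertex \emph{sharp} if it is a boundary vertex of degree $1$ different from $w$. By (b), sharp vertices are among the $v_i$. Assign angles as follows.
\begin{itemize}
\item At rank $1$, use $\pi/2$ at boundary vertices of degree at least $2$, and $\pi$ otherwise.
\item At sharp vertices, use $\pi$.
\item At other rank $2$ vertices, use $\pi/3$ if both edges of the corner are interior, and $0$ otherwise.
\end{itemize}
By (a)--(c), all vertices other than $w$ have non-positive curvature, and $w$ has curvature at most $\pi$. So some face $f$ has positive curvature.

Each non-sharp rank $2$ vertex of $f$ has exterior angle at least $2\pi/3$, so $f$ has at most two of them. Suppose it has exactly two. Each of them, say $v$, is joined along $f$ to a sharp vertex through a rank $1$ vertex $y$. Either the exterior angle at $v$ is $\pi$, or the edge $[v,y]$ is interior. In the second case $y$ is a boundary vertex of degree at least $2$, and the exterior angles at $v$ and $y$ add up to more than $\pi$. So the exterior angles of $f$ sum to at least $2\pi$, a contradiction.

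Thus all but at most one of the edges of the cycle of $\Gamma$ underlying $f$ belong to $C$. Since $C$ is induced, this cycle is $C$. Let $h$ be the chamber of $f$, and write $e_i=\{s_i,s_{i+1}\}$. For at least $k-1\ge 2$ consecutive indices $i$, the vertex $v_i$ is a sharp vertex of $f$, so that $\{r_i,r_{i+1}\}=\{hs_ih^{-1},hs_{i+1}h^{-1}\}$. This gives $r_i=hs_ih^{-1}$ for all $i$, and then $v_i=hv_{e_i}$ for all $i$.
\end{proof}

\section{Amenability at infinity}\label{sec:amenable}

This section supplies the boundary maps needed for Theorem \ref{thm:intro quantum}. The constructions on $D$ are adapted from \cite{HH20}. For $v$ of rank $2$, let $\partial_v$ be the boundary of the locally finite tree dual to the tiling $\Theta_v$. The group $G_v/Z_v$ acts properly on this tree. Put $\partial=\partial D\sqcup\bigsqcup_v\partial_v$, and fix $o\in D$.

\begin{lem}\label{lem:amenable}
The $G$-space $\partial$ is amenable.
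\end{lem}

\begin{proof}
Barycentric coordinates define an equivariant Lipschitz map $b\colon D\to\Prob(V(D))$. Let $R$ exceed twice the diameter of a triangle. For $\zeta\in\partial D$, let $c_\zeta$ be the ray from $o$ to $\zeta$, and put
\[
m_n(\zeta)=\frac1n\int_0^n b(c_\zeta(t))\otimes b(c_\zeta(t+R))\,dt .
\]
In a $\mathrm{CAT}(-1)$ space, the distance between asymptotic rays tends to $0$ after a shift of parameter. So the maps $m_n$ are asymptotically equivariant. Their values are supported on pairs of distinct vertices, which have cyclic stabilizers. On $\partial_v$, average instead over the first $n$ vertices of the ray from a base vertex of the dual tree. These vertices have virtually cyclic stabilizers in $G$.
\end{proof}

Let $\Omega_\infty\subset\beta G$ be the set of ultrafilters $\omega$ along which $xo$ converges to a point of $\partial D$. Let $\Omega_1$ be the set of ultrafilters that contain a coset of some $G_v$ with $v$ of rank $2$, but no coset of any $Z_c$ with $c\in V(I)$. Both families of subgroups are conjugation invariant, so left and right cosets need not be distinguished. The set $\Omega=\Omega_\infty\sqcup\Omega_1$ is invariant under left and right translations.

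\begin{lem}\label{lem:ultrafilter}
\begin{itemize}
\item[(1)] There is a Borel map $\zeta\colon\Omega\to\partial$ with $\zeta(g\omega h)=g\zeta(\omega)$ for all $g,h\in G$.
\item[(2)] There is a Borel map from $\beta G\setminus\Omega_\infty$ to the set of simplices of $D$ that is equivariant for left translations.
\end{itemize}
\end{lem}

\begin{proof}
(1) On $\Omega_\infty$ take the limit of $xo$. Let $\omega\in\Omega_1$. It contains a set $\{x\mid xv'=v\}$ with $v,v'$ of rank $2$. The pair $(v,v')$ is unique, because the common stabilizer of two vertices lies in some $Z_r$. Take $g_0$ with $g_0v'=v$. Then $\omega g_0^{-1}$ is concentrated on $G_v$ and has non-principal image in $G_v/Z_v$. It therefore converges to a point $\zeta(\omega)\in\partial_v$, which does not depend on $g_0$.

(2) Let $h_\omega(y)=\lim_{x\to\omega}(d(y,xo)-d(o,xo))$. Left translation of $\omega$ translates $h_\omega$, up to an additive constant. By hyperbolicity, $h_\omega$ is unbounded below exactly when $\omega\in\Omega_\infty$. Otherwise the set $\{h_\omega<\inf h_\omega+1\}$ is bounded, since $h_\omega$ would be below its infimum at the midpoint of two distant points of this set. Send $\omega$ to the open simplex containing the circumcenter of this set. Using a countable dense subset of $D$, one sees that all these sets and maps are Borel.
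\end{proof}

\begin{rem}\label{rem:exact}
The group $G$ is exact. This is due to \cite{HH20}. It also follows from \cite[Proposition 5.2.1]{BO08}, since the two proofs above give asymptotically equivariant Borel maps from $\beta G$ to the probability measures on a countable $G$-set with exact stabilizers.
\end{rem}

\section{The quantum automorphism of the intersection graph}\label{sec:quantum}

We now prove Theorem \ref{thm:intro quantum}, whose precise form is Theorem \ref{thm:quantum}. From here through Theorem \ref{thm:superrigid}, assume $M=L(G)=L(H)$. Then $H$ is countable, i.c.c.\ and exact. Let
\[
\M=M\tensor M=L(G\times G),\qquad \Delta\colon M\to\M,\quad\Delta(v_k)=v_k\otimes v_k\quad(k\in H).
\]
We view $\M$ as a subspace of $\HH=L^2(\M)=\ell^2(G\times G)$, on which it acts by left multiplication. Let $J$ be the canonical conjugation of $L^2(M)$. We have two commuting unitary representations of $G$ on $\HH$, namely
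\[
U_g=\Delta(u_g),\qquad R_g=1\otimes Ju_gJ .
\]
Define an antiunitary involution $j$ of $\HH$ by $j(v_a\otimes v_b)=v_{b^{-1}a}\otimes v_{b^{-1}}$ for $a,b\in H$. Checking on the unitaries $v_k$ gives $j\Delta(x)j=1\otimes JxJ$ for all $x\in M$. In particular,
\begin{equation}\label{eq:j}
jU_gj=R_g .
\end{equation}
Moreover, $j$ normalizes $JMJ\otimes1$ and preserves $L^2(M)\otimes1$.

For $S\subset G\times G$, let $P_S$ be the projection onto $\ell^2(S)$. For a subgroup $K<G\times G$, let $\B_K$ be the commutant of the right translations by $K$. It has the faithful normal semifinite trace $\Tr_K(T)=\sum_{x\in(G\times G)/K}\la T\delta_x,\delta_x\ra$. Put $\|T\|_K=\Tr_K(T^*T)^{1/2}$. We use two properties of this trace.

First, $\Tr_K(P)\le1$ for any projection $P\in\B_K$ whose conjugates by right translations, indexed by the cosets of $K$, are pairwise orthogonal. Second, $\|Tx\|\le\|T\|_K\|x\|_\infty$ for $x\in\M\subset\HH$. Hence, for $\xi\in\HH$ and unitaries $a,b\in\M$,
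\begin{equation}\label{eq:estimate}
\|T(a\xi b)\|\le\|T\|_K\|x\|_\infty+\|T\|\,\|\xi-x\|\qquad(x\in\M).
\end{equation}

\begin{defn}
A set $\mathcal S\subset\HH$ is \emph{$K$-tight} if for every $\e>0$ there is a finite $F\subset G\times G$ with $\|\xi-P_{FK}\xi\|<\e$ for all $\xi\in\mathcal S$. For a vertex $\gamma$ of $I$, let $f_\gamma(K)$ be the projection onto the closed subspace of vectors $\xi$ such that $\{U_g\xi\mid g\in Z_\gamma\}$ is $K$-tight.
\end{defn}

Part (2) of the next lemma is a form of Popa's intertwining criterion \cite{Pop06}. We write $\int dg$ for a fixed mean on $Z_\gamma$ that is invariant under translations and inversion.

\begin{lem}\label{lem:tight}
Let $K,L<G\times G$.
\begin{itemize}
\item[(1)] Let $\xi\in\HH$, and let $\mathcal S$ be a $K$-tight set of vectors $a\xi b$ with $a,b\in\M$ unitary. If $T\in\B_L$ and $\|T\|_L<\infty$, then $T\mathcal S$ is $K$-tight. This applies in particular to $T\in\M=\B_{G\times G}$.
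\item[(2)] The projection $f_\gamma(K)$ is the join of the projections of finite trace in $\B_K$ that commute with $U(Z_\gamma)$. If $f_\gamma(K)\xi=0$, then $\int\|P_{xK}U_g\xi\|^2dg=0$ for all $x\in G\times G$.
\item[(3)] A projection of finite trace in $\B_L$ that commutes with $U(Z_\gamma)$ also commutes with $f_\gamma(K)$. Moreover, $f_\gamma(K)f_\gamma(L)=f_\gamma(K\cap L)$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Cut $T$ down to finitely many cosets of $L$ and apply Kaplansky's density theorem. This approximates $T$ in $\|\cdot\|_L$ by finite linear combinations $T_0$ of operators $u_xP_Lu_y$ with $\|T_0\|\le\|T\|$. Each $T_0$ preserves $K$-tightness. By \eqref{eq:estimate}, the approximation is uniform on $\mathcal S$.

(2) Let $q$ be such a projection. Then $(1-P_{FK})U_gq\xi=(1-P_{FK})qU_g\xi$ tends to $0$ uniformly in $g$ as $F$ grows, by \eqref{eq:estimate}. So $q\le f_\gamma(K)$. On the other hand, the positive operator $\int U_g^*P_{FK}U_g\,dg\in\B_K$ has finite trace and commutes with $U(Z_\gamma)$. It therefore annihilates every $\xi$ orthogonal to the ranges of all such $q$. A non-zero $\xi$ with this property does not have a tight orbit. Both assertions follow.

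(3) By (1), such a projection preserves the range of $f_\gamma(K)$. By (2), $f_\gamma(L)$ then commutes with $f_\gamma(K)$. Finally, a set is tight for both $K$ and $L$ if and only if it is tight for $K\cap L$.
\end{proof}

For vertices $\gamma,c$ of $I$, define
\[
X_\gamma(c)=f_\gamma(G\times Z_c).
\]
By Lemma \ref{lem:tight}(1), conjugation by $U_gR_h$ maps $f_\gamma(G\times K)$ to $f_{g\gamma}(G\times hKh^{-1})$ for $K<G$. Thus
\begin{equation}\label{eq:equivariance}
U_gR_h\,X_\gamma(c)\,R_h^*U_g^*=X_{g\gamma}(hc).
\end{equation}
By \eqref{eq:j}, for each fixed $h$ the projections $U_g^*P_{G\times\{h\}}U_g$, $g\in G$, are pairwise orthogonal. Hence $f_\gamma(G\times\{1\})=0$. By Lemmas \ref{lem:basic}(1) and \ref{lem:tight}(3), the projections $X_\gamma(c)$ are pairwise orthogonal for fixed $\gamma$.

\begin{prop}\label{prop:location}
For every vertex $\gamma$ of $I$ we have $\sum_cX_\gamma(c)=1$.
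\end{prop}

\begin{proof}
Put $p_0=\sum_cX_\gamma(c)$ and $p_1=\bigvee_vf_\gamma(G\times G_v)\ge p_0$, where $v$ runs over the rank $2$ vertices. Both commute with all right translations, so they belong to $\M$. They also commute with $U(G_\gamma)$. Suppose $p_0\ne1$, and let $p$ be a non-zero projection among $1-p_1$ and $p_1-p_0$. Define a state on $\mathbb B(\HH)$ by
\[
\varphi(T)=\frac1{\tau(p)}\int\la T(U_gp),U_gp\ra\,dg .
\]
It is invariant under conjugation by $U(Z_\gamma)$. It satisfies $\varphi(x)=\tau(xp)/\tau(p)$ for $x\in\M$, and it is likewise normal on $\M'$. Let $(\pi,\eta)$ be its GNS representation and cyclic vector. Let $\mu$ be the measure on $\beta G$ given by $\varphi$ on $1\otimes\ell^\infty(G)$, and extend $\pi$ from this algebra to bounded Borel functions on $\beta G$. Since $(U_gp)^*=U_{g^{-1}}p$, the measure $\mu$ is invariant under inversion.

\emph{Step 1: $\mu(\Omega)=1$.} Suppose $p=p_1-p_0$. Then the vector $p$ is a limit of finite sums of vectors whose orbits are tight for groups $G\times G_v$. So $\mu$-almost every $\omega$ contains a coset of some $G_v$. By Lemma \ref{lem:tight}(2), cosets of the groups $Z_c$ are $\mu$-null. Hence $\mu(\Omega_1)=1$.

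Suppose $p=1-p_1$. Let $B$ be the preimage of a simplex under the map in Lemma \ref{lem:ultrafilter}(2). We show $\mu(B)=0$. Let $K$ be the stabilizer of the simplex, $Q=\pi(1_B)$, and $\mathbb E\colon\M\to L(G\times K)$ the conditional expectation. Write $u_y$ for $1\otimes u_y$. As $K$ lies in some $G_v$, Lemma \ref{lem:tight}(2) gives $g_n\in Z_\gamma$ with $\|\mathbb E(U_{g_n}pu_y)\|_2\to0$ for all $y\in G$. Choose contractions $a_n\in\CC[G\times G]$ with $\|a_n-U_{g_n}p\|_2\to0$.

For $g\in Z_\gamma$, the map $\pi(T)\eta\mapsto\pi(TU_g)\eta$ is a unitary commuting with $\pi$, hence with $Q$. Also $\pi(p)\eta=\eta$. Therefore
\[
\|Q\eta\|=\|Q\pi(U_{g_n}p)\eta\|=\lim_n\|Q\pi(a_n)\eta\|.
\]
The sets $yB$, $y\in G/K$, are disjoint, so
\[
Q\pi(a_n)\eta=\sum_{y\in G/K}Q\pi(a_n)\pi(1_{yB})\eta=\sum_{y\in G/K}Q\pi\big(\mathbb E(a_nu_y)u_y^*\big)\eta .
\]
The tails of the first sum are small uniformly in $n$, and each term of the second sum tends to $0$. Thus $\mu(B)=\|Q\eta\|^2=0$, and $\mu(\Omega_\infty)=1$.

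\emph{Step 2: the functional $T\otimes x\otimes y\mapsto\varphi(T\otimes xy)$ on $\mathbb B(L^2M)\odot M\odot M'$ is contractive for the minimal norm.} Let $G\times G$ act on $\beta G$ by $(g,h)\omega=g\omega h^{-1}$. The map $\omega\mapsto(\zeta(\omega),\zeta(\omega^{-1}))\in\partial\times\partial$ is equivariant and defined on an invariant conull set. By Lemma \ref{lem:amenable}, there are Borel maps $m_n\colon\beta G\to\Prob(G\times G)$ with $\int\|m_n(k\omega)-km_n(\omega)\|_1d\mu\to0$ for all $k\in G\times G$. Put
\[
\eta_n=\sum_{k\in G\times G}\pi\big(m_n(\cdot)(k)^{1/2}\big)\eta\otimes\delta_k,\qquad \sigma(g,h)=u_gJu_hJ .
\]
The $\eta_n$ are unit vectors, and $\la(\pi(T\otimes\sigma(k))\otimes\lambda_k)\eta_n,\eta_n\ra\to\varphi(T\otimes\sigma(k))$, where $\lambda$ is the regular representation of $G\times G$. By Fell's absorption principle, $|\varphi(\sum_kT_k\otimes\sigma(k))|\le\|\sum_kT_k\otimes\lambda_k\|$ for finite sums. Now apply Lemma \ref{lem:reflexive} twice, using that $G$ is exact.

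\emph{Step 3.} Consider the functional
\[
x\otimes JyJ\mapsto\varphi\big(\Delta(x)\,(J\otimes J)\Delta(y)(J\otimes J)\big)
\]
on $M\odot M'$. Its value at $v_k\otimes Jv_lJ$ is the value of the functional of Step 2 at $v_kJv_lJ\otimes v_k\otimes Jv_lJ$. By Fell's principle for $H\times H$, it is contractive for the minimal norm on the tensor product of the reduced $C^*$-algebras of $H$. Since $H$ is exact, Lemma \ref{lem:reflexive} extends this to $M\odot M'$.

For $g\in G_\gamma$, the unitary $U_g$ commutes with $p$ and with $U(Z_\gamma)$. So the functional takes the value $1$ at $u_g\otimes Ju_gJ$. Hence $\|\sum_{g\in F}u_g\otimes Ju_gJ\|=|F|$ for every finite $F\subset G_\gamma$. By Kesten's criterion $G_\gamma$ is amenable, contradicting Lemma \ref{lem:basic}(3).
\end{proof}

\begin{thm}\label{thm:quantum}
The projections $X_\gamma(c)$ form a local quantum isomorphism $I\to I$. They satisfy \eqref{eq:equivariance} and $X_\gamma(c)=jX_c(\gamma)j$.
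\end{thm}

\begin{proof}
Let $\delta\neq\gamma$. Take projections $q\le X_\gamma(c)$ and $q_0\le X_c(\delta)$ of finite trace as in Lemma \ref{lem:tight}(2). By \eqref{eq:j}, $q'=jq_0j$ belongs to $\B_{G\times Z_c}$. Since $Z_\gamma\cap Z_\delta=\{1\}$, we have
\[
\sum_{g\in Z_\gamma}\|q_0R_g^*\xi\|^2\le\Tr_{G\times Z_\delta}(q_0)<\infty
\]
for each canonical basis vector $\xi$ of $\ell^2(G\times G)$. So $U_gq'U_g^*=jR_gq_0R_g^*j$ tends strongly to $0$ as $g\to\infty$ in $Z_\gamma$. The normal functional $\Tr_{G\times Z_c}(q\,\cdot)$ is invariant under conjugation by these $U_g$. Hence $qq'=0$.

Thus $X_\gamma(c)$ is orthogonal to $jX_c(\delta)j$ for every $\delta\ne\gamma$. By Proposition \ref{prop:location}, $X_\gamma(c)\le jX_c(\gamma)j$, and equality follows by symmetry. In particular, the columns are measurements.

Let $\gamma,\delta$ be adjacent. By \eqref{eq:equivariance}, $X_\gamma(c)$ commutes with $U(Z_\delta)$ and belongs to $\B_{G\times G_c}$. Its trace there is at most $1$, because its right translates are orthogonal. By Lemma \ref{lem:tight}, it commutes with $X_\delta(d)$, and
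\[
X_\gamma(c)X_\delta(d)\le f_\delta(G\times G_c)f_\delta(G\times Z_d)=f_\delta(G\times(G_c\cap Z_d)).
\]
If this product is non-zero, then $G_c\cap Z_d\neq\{1\}$, and $c\neq d$ by orthogonality in columns. So $c$ and $d$ are adjacent by Lemma \ref{lem:basic}(1). Conjugating by $j$ gives the converse implication.
\end{proof}

\section{Rigidity along an edge}\label{sec:dihedral}

This section builds, for each edge $e$ of $\Gamma$, an abelian algebra normalized by $U(G_e)$. We then use it to show that $X$ preserves the types of rank $2$ vertices (Proposition \ref{prop:types}).

\begin{lem}\label{lem:Phi}
We have $X_\gamma(c)=0$ if exactly one of $\gamma,c$ belongs to $\R$. For each edge $e=\{s,t\}$ of $\Gamma$, the measurements $X_r$ with $r\in\Theta_{v_e}$ commute. Their joint measurement $\Phi_e$ takes values in the isomorphisms from $\Theta_{v_e}$ to the graphs $\Theta_c$. It generates the same von Neumann algebra as $X_s$, $X_t$ and $X_{sts^{-1}}$.
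\end{lem}

\begin{proof}
Suppose $X_r(c)\ne0$ with $r\in\R$ and $c$ of rank $2$. Lemmas \ref{lem:distance}(2) and \ref{lem:shortest} give a quantum isomorphism $I[r]\to\Theta_c$, which is local. Take an edge $\{w,w'\}$ of $I[r]$. The vertices $w'$ and $z_ww'$ lie in different components of $T_r\setminus\{w\}$. By Lemma \ref{lem:shortest}, they lie in different components of $I[r]\setminus\{w\}$. But $\Theta_c$ has no separating vertex. This contradicts Lemma \ref{lem:distance}(1), applied to a joint eigenvector of $X_w$ and $X_{w'}$. The case $X_v(b)\neq0$, with $v$ of rank $2$ and $b\in\R$, is excluded by conjugating by $j$.

For the remaining assertions, apply Lemma \ref{lem:tiling} on the range of each $X_{v_e}(c)$. Note that $t,s,sts^{-1}$ are consecutive vertices of a polygon.
\end{proof}

A \emph{turn} of $\Gamma$ is a path $\kappa=(t,s,r)$ with $t\ne r$. By Lemma \ref{lem:Phi}, $X_s$ commutes with $X_t$ and with $X_r$. Call $\kappa$ \emph{good} if $X_s(b)X_t(a)X_r(d)=0$ unless $a$ and $d$ are at distance $2$ in the forest $F_b$. For a good turn and $h\in G$, put
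\[
E^\kappa(h)=\sum_{b\in hV(\Gamma)h^{-1}}X_s(b)\,X_t(N_b(h))\,X_r(N_b(h)).
\]

\begin{lem}\label{lem:turn}
The family $E^\kappa$ is a measurement on the set of chambers. It commutes with $X_s$, $X_t$ and $X_r$, is unchanged when $\kappa$ is reversed, and satisfies $R_gE^\kappa(h)R_g^*=E^\kappa(gh)$.
\end{lem}

\begin{proof}
Work on the range of $X_s(b)$. Let $a\in N_b(h)$ and $S=N_b(h)\setminus\{a\}$. For $a'\ne a$, the set of vertices at distance $2$ from both $a$ and $a'$ in $F_b$ either has at most one element or equals $N_b(h')\setminus\{a,a'\}$ for a common neighbor $h'$. So it is contained in $S$ or disjoint from $S$. By Lemma \ref{lem:commute}, $X_t(a)X_r(N_b(h))=X_t(a)X_r(S)$ is a projection. For fixed $a$, the sets $S$ are disjoint as $h$ varies, and these projections sum to $X_t(a)$. Hence $E^\kappa$ is a measurement commuting with $X_s$ and $X_t$. Taking adjoints exchanges $t$ and $r$. Equivariance follows from \eqref{eq:equivariance}.
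\end{proof}

\begin{lem}\label{lem:cycle}
Let $C=(s_1,\dots,s_k)$ be a cycle of $\Gamma$ with edges $e_i=\{s_i,s_{i+1}\}$. Assume one of the following.
\begin{itemize}
\item[(i)] $C$ is a shortest cycle through $e_1$.
\item[(ii)] $C$ is induced, and each $X_{v_{e_i}}$ is supported on vertices of type $e_i$.
\end{itemize}
Then the turns $(s_k,s_1,s_2)$ and $(s_1,s_2,s_3)$ are good and define the same measurement $E$. In case {\rm(ii)}, $E(h)\le X_{s_1}(hs_1h^{-1})$.
\end{lem}

\begin{proof}
Let $O_i$ be the joint measurement of $X_{s_i},X_{v_{e_i}},X_{s_{i+1}}$. Let $\xi\neq0$ lie in the range of $O_1(a_1,c_1,a_2)$. Given a value of $O_k$ charged by $\xi$, apply Lemma \ref{lem:chain} to $O_2,\dots,O_k$. This extends it to a closed walk $(a_1,c_1,\dots,a_k,c_k)$ in $I$, all of whose entries are charged by $\xi$. Here $a_i,a_{i+1}$ are adjacent in $\Theta_{c_i}$, and $c_i\neq c_1$ for $i\ne1$.

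In case (i), Lemmas \ref{lem:shortest} and \ref{lem:distance}(2) give $\ell(c_1)=\ell(v_{e_1})=2k-2$. So the walk is a shortest cycle through $c_1$, and it lies in a chamber. In case (ii), it has the form $hC$ by Lemma \ref{lem:induced}. In both cases $a_k$ and $a_2$ are at distance $2$ in $F_{a_1}$. Thus the first turn is good, and so is the second by symmetry.

Now assume that $\xi$ also lies in the range of $E^{(s_1,s_2,s_3)}(h)$. Then $a_1,a_3\in N_{a_2}(h)$. Since $F_{a_2}$ is a forest, the chamber of the walk is $h$. So $a_2$ and every value of $X_{s_k}$ charged by $\xi$ lie in $N_{a_1}(h)$. Hence $E^{(s_k,s_1,s_2)}(h)\xi=\xi$, and the two measurements agree. In case (ii) we also get $a_1=hs_1h^{-1}$.
\end{proof}

For an edge $e=\{s,t\}$, choose a shortest cycle through $e$, and let $E_e$ be the measurement given by Lemma \ref{lem:cycle}(i). Let $\A_e$ be the von Neumann algebra generated by $\Phi_e$ and $E_e$.

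\begin{prop}\label{prop:Ae}
The algebra $\A_e$ is abelian and atomic, and it is normalized by $U(G_e)$ and $R(G)$. Its atoms have finite trace in $\B_{G\times\{1\}}$ and are permuted freely by $R(G)$. For each $c$, the atoms below $X_{v_e}(c)$ meet at most four $R(G)$-orbits.
\end{prop}

\begin{proof}
Write $E_e=E^{(t,s,r)}$, $v=v_e$ and $v'=v_{\{s,r\}}$. Fix $b$ and $c$. For a rank $1$ neighbor $y$ of $c$ in $T_b$, let $S_y$ be the set of neighbors of $y$ in $T_b$ other than $c$. For a neighbor $a$ of $b$ in $\Theta_c$, the chambers $h$ over the edge $\{a,b\}$ correspond bijectively to these vertices $y$, since $\Lambda_c\to\Theta_c$ is a covering. Write $y=y(h)$.

A vector in the range of $X_s(b)X_t(a)E_e(h)$ charges only values of $X_r$ in $N_b(h)\setminus\{a\}$. Hence it charges only values of $X_{v'}$ in $S_{y(h)}$. It follows that
\[
Y(b,c,y):=X_{v'}(S_y)X_s(b)X_v(c)=\sum_{a,h\,:\,y(h)=y}X_s(b)X_t(a)E_e(h).
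\]
So $Y$ is a measurement commuting with $X_s$ and $X_t$, and $\A_e$ is generated by $\Phi_e$ and $Y$.

The element $s$ fixes the vertices $s,v,v'$ of $I$, so $U_s$ commutes with $Y$. Therefore $Y$ also commutes with $U_sX_tU_s^*=X_{sts^{-1}}$, and so with $\Phi_e$. This shows that $\A_e$ is abelian and normalized by $U_s$. By Lemma \ref{lem:cycle}, $E_e$ also comes from a turn at $t$, so the same holds for $U_t$.

The atoms are the non-zero projections $\Phi_e(\psi)E_e(h)$, where $\psi\colon\Theta_v\to\Theta_c$ is an isomorphism and $h$ lies over the edge $\psi(\{s,t\})$. The group $G$ acts freely and transitively on chambers. Given $c$ and $h$, there are at most four choices of $\psi$. The remaining assertions follow.
\end{proof}

\begin{lem}\label{lem:height}
Let $G_e\subset K\subset G$ be a subgroup. Suppose that $U(K)$ normalizes $\A_e$ and has finite orbits on the set of $R(G)$-orbits of atoms. Then $\inf_{g\in K}\hgt_H(u_g)>0$. The hypothesis holds for $K=G_e$.
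\end{lem}

\begin{proof}
Choose an atom $P$ with $2\e:=\|P1\|>0$, where $1\in\M\subset\HH$. There are atoms $P_1,\dots,P_n$ such that each $U_gPU_g^*$, $g\in K$, equals some $R_h^*P_iR_h$. Then $\|P_iR_hU_g1\|=2\e$. Choose a finite $F\subset G$ with $\|P_i(1-P_{G\times F})\|_{G\times\{1\}}<\e$ for all $i$. By \eqref{eq:estimate}, $\|P_{G\times Fh}U_g1\|\ge\e$. Write $u_g=\sum_{k\in H}\alpha_kv_k$, so that $U_g1=\sum_k\alpha_kv_k\otimes v_k$. Then
\[
\e^2\le\sum_{k\in H}|\alpha_k|^2\sum_{x\in Fh}|\tau(v_ku_x^*)|^2\le|F|\,\hgt_H(u_g)^2 .
\]
The last assertion holds because $U(G_e)$ commutes with each $X_{v_e}(c)$.
\end{proof}

So far we have used only the second tensor factor of $\M$. The next proof uses both.

\begin{prop}\label{prop:types}
For every edge $e$, the measurement $X_{v_e}$ is supported on vertices of type $e$.
\end{prop}

\begin{proof}
Let $v=v_e$ and $s\in e$. With the notation of the last proof, $\|P_{G\times\{g\}}U_g1\|^2=\sum_k|\alpha_k|^4\ge\hgt_H(u_g)^4$. This is bounded below on $Z_v$ by Lemma \ref{lem:height}. Hence $X_v(v)\neq0$ by Lemma \ref{lem:tight}(2). It remains to show that $X_v$ is supported on a single $G$-orbit.

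Put $X'_\gamma(c)=f_\gamma(Z_c\times G)$. The flip of $\HH$ commutes with $U(G)$ and exchanges $X$ and $X'$. For an edge $\beta=(c,b)$ of $I$ with $b\in\R$, put
\[
W(\beta)=X_v(c)X_s(b),\qquad W'(\beta)=X'_v(c)X'_s(b).
\]
The stabilizer $G_\beta=Z_c\times Z_b$ is isomorphic to $\ZZ^2$. The projections $X'_v(c)$ and $X'_s(b)$ have finite trace in $\B_{G_c\times G}$ and $\B_{G_b\times G}$, and they commute with $U(Z_v)$ and $U(Z_s)$. So $W$ and $W'$ commute by Lemma \ref{lem:tight}(3). Summing over representatives of the $G\times G$-orbits of pairs of edges, we have
\begin{equation}\label{eq:mass}
\sum_{(\beta',\beta)}\Tr_{G_{\beta'}\times G_\beta}\big(W'(\beta')W(\beta)\big)=1 .
\end{equation}
We show that each term is an integer. Then only one term is non-zero, which proves the proposition.

First, every atom $P$ of $\A_e$ commutes with $W'$. Indeed, let $\gamma\in\{v,s\}$ and let $\xi$ lie in the range of $X'_\gamma(c)$. For $g$ in a finite index subgroup of $Z_\gamma$, there is $h=h(g)$ with $U_gP\xi=R_h^*PR_hU_g\xi$. The operators $R_h$ commute with the projections that define $(Z_c\times G)$-tightness. By Lemma \ref{lem:tight}(1), these vectors $U_gP\xi$ form a $(Z_c\times G)$-tight set, and then so does the whole $Z_\gamma$-orbit of $P\xi$. Thus $P$ preserves the range of $X'_\gamma(c)$.

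Now consider the right action of $G_{\beta'}\times G_\beta\cong\ZZ^4$ on the range of $W'(\beta')W(\beta)$. The corresponding term of \eqref{eq:mass} is the integral, for Haar measure on $\TT^2\times\TT^2$, of the integer-valued spectral multiplicity function of this action. The atoms of $\A_e$ split the range into subspaces that are preserved by $G_{\beta'}\times\{1\}$ and permuted freely by $\{1\}\times G_\beta$. So the representation is the tensor product of a representation of $G_{\beta'}$ with $\ell^2(G_\beta)$. Its multiplicity function is therefore independent of the second variable. By the flip symmetry it is also independent of the first. Hence it is almost everywhere constant, and its integral is an integer.
\end{proof}

\section{$W^*$-superrigidity}\label{sec:superrigid}

The two implications of Theorem \ref{thm:main} are Theorem \ref{thm:superrigid} and Proposition \ref{prop:converse}. We first glue the measurements attached to the turns.

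\begin{lem}\label{lem:glue}
All turns that lie on induced cycles of $\Gamma$ define the same measurement $E$. It satisfies $E(h)\le X_s(hsh^{-1})$ for all $s\in V(\Gamma)$, and $E_e=E$ for every edge $e$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:types} and Lemma \ref{lem:cycle}(ii), the turns on any one induced cycle are good and define the same measurement.

Fix $s\in V(\Gamma)$. Let $\Sigma_s$ be the graph on the neighbors of $s$ in which $t$ and $r$ are adjacent when $(t,s,r)$ lies on an induced cycle. This is the case as soon as $t$ and $r$ are joined by a path whose interior avoids $s$ and all its neighbors: take a shortest such path. Cut paths in $\Gamma\setminus\{s\}$ and in $\Gamma\setminus\{s,t\}$ at the neighbors of $s$. Since $\Gamma$ is twistless, this shows that $\Sigma_s$ and every $\Sigma_s\setminus\{t\}$ are connected. So any two edges of $\Sigma_s$ with a common vertex lie on a cycle.

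Let $(r_1,\dots,r_k)$ be a cycle of $\Sigma_s$, and let $\xi$ lie in the range of $X_s(b)X_{r_1}(a_1)E^{(r_1,s,r_2)}(h)$. Let $a_k$ be a value of $X_{r_k}$ charged by $\xi$. Lemma \ref{lem:chain}, applied on the range of $X_s(b)$, gives charged values $a_2,\dots,a_{k-1}$ such that cyclically consecutive $a_i$ are at distance $2$ in $F_b$. Moreover $a_1,a_2\in N_b(h)$. The $a_i$ are distinct, because $T_{a_i}\cap T_b$ has type $\{s,r_i\}$ by Proposition \ref{prop:types}. Since $F_b$ is a forest, it follows that $a_k\in N_b(h)$. Hence $E^{(r_1,s,r_k)}=E^{(r_1,s,r_2)}$.

Thus all edges of $\Sigma_s$ give the same measurement. A shortest cycle through an edge $e=\{s,t\}$ is induced, so the measurements at $s$ and at $t$ both equal $E_e$. Connectedness of $\Gamma$ and Lemma \ref{lem:cycle} finish the proof.
\end{proof}

\begin{thm}\label{thm:superrigid}
If $\Gamma$ is twistless, then $G$ is $W^*$-superrigid.
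\end{thm}

\begin{proof}
Use the given isomorphism to identify $L(G)$ with $L(H)$, and keep the notation above. Let $e=\{s,t\}$ be an edge. By Lemma \ref{lem:glue}, the von Neumann algebra generated by $E$ contains $X_s$ and $X_t$. So the algebra generated by $E$ and $U_sEU_s^*$ contains $X_{sts^{-1}}$, and hence $\Phi_e$. By Proposition \ref{prop:Ae}, this algebra equals $\A_e$.

This description of $\A_e$ depends only on $s$. Since $\Gamma$ is connected, all the $\A_e$ coincide, and this common algebra is normalized by all of $U(G)$. By Propositions \ref{prop:Ae} and \ref{prop:types}, its atoms form at most four $R(G)$-orbits. Lemma \ref{lem:height} gives $\inf_{g\in G}\hgt_H(u_g)>0$, and Theorem \ref{thm:IPV} applies.
\end{proof}

\begin{prop}\label{prop:converse}
If $\Gamma$ is not twistless, then $G$ is not $W^*$-superrigid.
\end{prop}

\begin{proof}
If $\Gamma$ has no edge, then $G$ is free, and replacing a free factor $\ZZ$ by $\ZZ^2$ gives a different group with the same von Neumann algebra. Otherwise $G=G_1*_BG_2$ in one of the following ways, with $c\in G_1$ centralizing $B$ and with standard generators $g_i\in G_i\setminus B$.
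\begin{itemize}
\item $\Gamma$ is disconnected, $B=\{1\}$, $G_1$ comes from a component containing an edge $\{s,t\}$, $c=s$ and $g_1=t$.
\item $B=\la s\ra$ for a separating vertex $s$, and $c=s$.
\item $B=G_e$ for a separating edge $e$, and $c=z_{v_e}$.
\end{itemize}
In the first case $\la c\ra\cap g_1\la c\ra g_1^{-1}=\{1\}$. In the other two, $\la c\ra\cap g_iBg_i^{-1}=\{1\}$ for $i=1,2$. Both statements follow from Lemma \ref{lem:basic}(1). By the normal form theorem for amalgams, for fixed $n$ the elements
\[
g_1c^{i_1}g_2c^{j_1}\cdots g_1c^{i_n}g_2c^{j_n}
\]
are distinct for distinct tuples of exponents.

Choose a unitary $w\in L(\la c\ra)$ with $\hgt_G(w)<1$. Let $\theta$ be the trace-preserving automorphism of $L(G)$ that is the identity on $L(G_1)$ and conjugation by $w$ on $L(G_2)$. Approximating $w$ by its Fej\'er means, we get
\[
\hgt_G\big(\theta(u_{g_1g_2}^n)\big)\le\hgt_G(w)^{2n}\to0 .
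\]
If $\theta$ had the form $u_g\mapsto\chi(g)w'u_{\delta(g)}w'^*$, then every $\theta(u_g)$ would be within $1/2$ in $\|\cdot\|_2$ of an element whose support has bounded size. The heights would then be bounded below, a contradiction.
\end{proof}

\begin{rem}
Some lower bound on the labels is necessary, as the right-angled case shows. The full strength of the bound $6$ is used only in Lemma \ref{lem:induced}. I do not know whether Theorem \ref{thm:main} holds for all labels at least $3$.
\end{rem}

\end{document}
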